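\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{con}{Conventions}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\GL}{GL}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
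\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}

\title[Ample cotangent bundles in small degree]{Ampleness of cotangent bundles of general complete intersections of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a general complete intersection of dimension $n$ and codimension $c\geq 160n$ in a complex projective space has ample cotangent bundle as soon as its degrees are at least $2$. This includes intersections of quadrics, and answers a question of Coskun and Riedl with a bound of the optimal order. We then treat every codimension $c\geq n$. For hypersurfaces of degree $d\geq2$, we show that ampleness is governed by the quantity $d(c-n+1)^2/n^2$: it holds when this quantity exceeds an absolute constant, and fails when it is below another one. The proofs use holomorphic Morse inequalities averaged over a Gaussian ensemble and, in small codimension, a specialization to characteristic $2$.
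\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

The goal of this paper is to determine, up to an absolute constant, for which dimensions, codimensions and degrees a general complete intersection has ample cotangent bundle. Our first concern is the smallest possible degree, namely intersections of quadrics.

Let us review what is known. Consider a smooth complete intersection $X\subset\PP^N$ of dimension $n$, codimension $c$ and multi-degree $(d_1,\dots,d_c)$. By \cite{Sch}, the cotangent bundle $\Omega_X$ can be ample only if $c\geq n$. In \cite{Deb}, Debarre conjectured that it is ample when $c\geq n$, $X$ is general and the degrees are large. Brotbek proved this for surfaces in \cite{Bro14}, and for $c\geq 3n-2$ and equal degrees $d\geq 2N+3$ in \cite{Bro16}. The full conjecture was proved by Brotbek--Darondeau \cite{BD} and by Xie \cite{Xie}. The latter obtained the bound $d_i\geq N^{N^2}$, and Deng \cite[Theorem A]{Deng} showed that a common degree $d\geq(2N)^{N+3}$ is enough.

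The work closest to ours is that of Coskun and Riedl \cite{CR}. For $n\geq2$ and $c\geq 2n-2$, they prove that $\Omega_X$ is ample for general $X$ as soon as
\[
d_i\geq \frac{(2n-2)(24n-28)}{N-3n+3}+2 .
\]
In particular, degrees $d_i\geq3$ are enough when $N\geq 48n^2-101n+53$. This bound never reaches $2$, and they end their paper by raising the question whether $d_i\geq 2$ is enough when $c$ is large with respect to $n$. We answer it positively, and we only need $c$ to be linear in $n$.

\medskip

Let us now describe the content of the paper. In Section \ref{sect: flag}, we recall how to see $\PP(TX)$ as a zero locus in a flag variety. In Section \ref{sect: tools}, we set up three tools. The first one produces a section of a line bundle on a universal family. We apply Demailly's Morse inequalities \cite{Dem85} to a random member of the family, and the averaged Morse integral becomes a statement about the smallest eigenvalue of a random matrix. For quadrics, this gains a factor of order $n$ over the algebraic Morse inequality used in \cite{Bro14,CR}. Probabilistic estimates of Morse integrals appear, in a different form, in \cite{Dem11}, and the curvature of random complete intersections is studied through the Kac--Rice formula in \cite{AG}. The other two tools are versions of known ones: the differentiation of sections on a universal family \cite{Siu,DMR,Bro14,Dar}, and the Grassmannian technique of Riedl and Yang \cite{RY}. These two were first combined for cotangent bundles in \cite{CR}.

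In Section \ref{sect: large}, we deduce the following (see Theorem \ref{thm: quadrics}):

\begin{theoremi}\label{thmi: quadrics}
Let $n\geq1$, $c\geq160n$ and $d_1,\dots,d_c\geq2$. A general complete intersection of multi-degree $(d_1,\dots,d_c)$ in $\PP^{n+c}$ has ample cotangent bundle.
\end{theoremi}

The Grassmannian technique doubles the dimension of $X$, so that this argument cannot reach codimensions close to $n$. In Section \ref{sect: all}, we get around this in characteristic $2$. There, equations of the form $\sum_j g_j^2s_j$ make $\PP(TX)$ map to a model in which the point and the tangent direction are independent. One can then enlarge the space of directions without enlarging the space of points. The idea of mapping $\PP(TX)$ to a universal model by means of Fermat-type equations is due to Brotbek and Darondeau \cite{BD}. We obtain (see Theorem \ref{thm: all}):

\begin{theoremi}\label{thmi: all}
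Let $c\geq n\geq1$ and $N=n+c$. Suppose that
\[
d_1,\dots,d_c\geq 10^4\Big(\frac{N}{c-n+1}\Big)^2 .
\]
A general complete intersection of multi-degree $(d_1,\dots,d_c)$ in $\PP^N$ has ample cotangent bundle.
\end{theoremi}

Finally, in Section \ref{sect: necessary}, we show that both theorems are of the right order (see Propositions \ref{prop: nec 1} and \ref{prop: nec 2}):

\begin{theoremi}\label{thmi: nec}
Let $c\geq n\geq2$, and let $X\subset\PP^{n+c}$ be a smooth complete intersection of $c$ hypersurfaces of degree $d$, with $\Omega_X$ ample. Then
\[
d(c-n+1)(c-n+2)>(n-1)(2n-1).
\]
If $d=2$, then moreover $c\geq(8-o(1))n$ as $n\to\infty$.
\end{theoremi}

Applying Theorem \ref{thmi: quadrics} when $c\geq160n$, and Theorem \ref{thmi: all} when $N<161n$, one obtains a statement which is uniform in the three parameters:

\begin{corollaryi}
Let $c\geq n\geq2$ and $d\geq2$. The cotangent bundle of a general complete intersection of $c$ hypersurfaces of degree $d$ in $\PP^{n+c}$
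\begin{itemize}
\item is ample if $d(c-n+1)^2\geq 3\cdot10^8\,n^2$;
\item is not ample if $d(c-n+1)^2\leq \frac38\, n^2$.
\end{itemize}
\end{corollaryi}

We do not determine the best constants. For quadrics, the asymptotic threshold for $c/n$ is only located between $8$ and $160$.

\begin{con}
Varieties are complex unless another field is mentioned, and $\PP(E)$ denotes the bundle of lines in $E$. We write line bundles additively, and we identify a real $(1,1)$-form with the associated Hermitian form. A Gaussian matrix is a matrix with independent standard complex Gaussian entries, and $\|\cdot\|$ is the operator norm. The facts on such matrices that we need are gathered in Appendix \ref{appendix}.
\end{con}

\section{Projectivized tangent bundles inside the flag variety.}\label{sect: flag}

\subsection{Rank two bundles on the flag variety.}

Denote by $\FF_N$ the variety of pairs $(x,\ell)$, where $\ell\subset\PP^N$ is a line and $x\in\ell$. It carries tautological bundles $U_1\subset U_2\subset\OO^{N+1}$. Set
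\[
H=U_1^\vee,\qquad \sigma=\det U_2^\vee,\qquad \xi=\sigma-2H .
\]
One has $\FF_N\simeq\PP(T\PP^N)$, with $\OO(-1)=\mathcal{H}om(U_1,U_2/U_1)$, so that $\xi=\OO(1)$. The classes $H$ and $\sigma$ are nef, and $\xi+3H=\sigma+H$ is ample.

For $d\geq1$, let $\cP_d$ be the quotient of $S^dU_2^\vee$ by the forms vanishing to order at least $2$ at $x$. This rank two bundle is an extension of $dH$ by $\xi+dH$, whence
\begin{equation}\label{eq: det}
\det\cP_d=\xi+2dH .
\end{equation}
Forms of degree $d$ on $\PP^N$ define sections of $\cP_d$, and these generate $\cP_d$. A tuple $F=(F_1,\dots,F_c)$ of forms of degrees $d_1,\dots,d_c$ thus defines a section of $\bigoplus_k\cP_{d_k}$, whose zero scheme we denote by $Y_F\subset\FF_N$. If $F$ defines a smooth complete intersection $X$, then $Y_F=\PP(TX)$, and $\Omega_X$ is ample if and only if $\xi$ is ample on $Y_F$. This description is the one of \cite[Sections 2.3 and 2.4]{Ete}. It makes sense over $\Z$, and for any $F$.

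\subsection{Reduction to a single example.}

\begin{lemma}\label{lemma: open}
Suppose that there exist an algebraically closed field, a tuple $F$ of multi-degree $(d_1,\dots,d_c)$ over this field, and a rational number $t>0$, such that $\xi-tH$ is nef on $Y_F$. Then a general complex complete intersection of this multi-degree in $\PP^N$ has ample cotangent bundle.
\end{lemma}

\begin{proof}
Since $(3+t)\xi=3(\xi-tH)+t(\xi+3H)$, the class $\xi$ is ample on $Y_F$. The schemes $Y_F$ form a proper family over an affine space over $\Z$. The locus where $\xi$ is ample on the fibre is open \cite[9.6.4]{EGA}; no flatness is required. This locus is not empty, so it contains the generic point.
\end{proof}

\section{Three tools.}\label{sect: tools}

Throughout this section, $\GG$ is a product of general linear groups, and $P$ is a product of partial flag varieties, homogeneous under $\GG$. We are given a representation $W$ of $\GG$, and an exact sequence of homogeneous vector bundles
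\[
0\longrightarrow\cM\longrightarrow W\otimes\OO_P\longrightarrow E\longrightarrow0 .
\]
Denote by $\cY\subset W\times P$ the total space of $\cM$. It is smooth and irreducible, and its fibre $Y_f$ over $f\in W$ is the zero scheme of the section of $E$ defined by $f$. Line bundles on $P$ are pulled back to $\cY$ without change of notation.

\subsection{Averaged Morse inequalities.}

Work over $\C$. Endow $W$ with a Hermitian product invariant under the unitary subgroup of $\GG$, and with the associated Gaussian measure. Let $\Lambda$ be a line bundle on $P$, with invariant curvature form $\Theta$. Fix $o\in P$, and Hermitian products on $T_oP$ and $E_o$. For a surjective linear map $J\colon T_oP\to E_o$, set
\[
\cI(J)=\det(JJ^*)\det(\Theta_{|\Ker J})
\]
if $\Theta_{|\Ker J}$ has at most one negative eigenvalue. Set $\cI(J)=0$ in all other cases.

Let $D=\dim P-\operatorname{rank}E$. Up to a positive constant, $\det(JJ^*)\det(\Theta_{|\Ker J})$ is the coefficient of the top degree form $\Theta^D\wedge J^*\mathrm{vol}_{E_o}$. A change of the two Hermitian products therefore multiplies $\cI$ by a positive constant. For $f\in\cM_o$, let $J_f\colon T_oP\to E_o$ be the derivative at $o$ of the section defined by $f$.

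\begin{proposition}\label{prop: Morse}
Suppose that $\EE\,\cI(J_f)>0$, where $f$ is Gaussian in $\cM_o$. Then $H^0(\cY,\nu\Lambda)\neq0$ for some $\nu\geq1$.
\end{proposition}

\begin{proof}
Let $W^\circ\subset W$ be a dense Zariski open set over which $\cY\to W$ is smooth. For $f\in W^\circ$, let $Y_f(\leq1)$ be the locus where $\Theta_{|Y_f}$ has at most one negative eigenvalue. Demailly's theorem \cite{Dem85} states that
\[
h^0(Y_f,\nu\Lambda)\geq\frac{\nu^D}{D!}\int_{Y_f(\leq1)}\Theta^D-o(\nu^D).
\]
Let $\mu$ be the Gaussian volume form of $W$. Integrate $\mu\wedge\Theta^D$ over the union of the sets $Y_f(\leq1)$, using the two projections of $\cY$. The tangent space of $\cY$ at $(f,o)$ is given by the equation $\dot f(o)+J_f\dot p=0$. Write $W=\cM_o\oplus\cM_o^\perp$. On this tangent space, $\mu$ is a constant multiple of the wedge product of the Gaussian form of $\cM_o$ with $J_f^*\mathrm{vol}_{E_o}$. As the unitary group acts transitively on $P$, one obtains the Kac--Rice formula
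\[
\int_W\Big(\int_{Y_f(\leq1)}\Theta^D\Big)\mu=\kappa\,\EE\,\cI(J_f),\qquad\kappa>0 .
\]
The integrals converge absolutely, since $|\cI(J_f)|$ has polynomial growth.

The Morse integral is thus positive on a set of positive measure. Hence, for some $\nu\geq 1$, the set $\{f\in W^\circ : h^0(Y_f,\nu\Lambda)>0\}$ has positive measure. It is Zariski closed in $W^\circ$, so it equals $W^\circ$. The direct image of $\nu\Lambda$ on the affine space $W$ has positive rank, and therefore has a non-zero global section.
\end{proof}

We shall evaluate $\cI$ by means of the following lemma.

\begin{lemma}\label{lemma: linear}
Consider a linear map $J(u,v)=Gu+Cv$ on $\C^p\oplus\C^q$, with $G$ injective and $C$ surjective. Let $\Theta=|v|^2-u^*Tu$, where $T$ is positive definite. Set $Q=G^*(CC^*)^{-1}G$, and let $x_1\geq\dots\geq x_p>0$ be the eigenvalues of $TQ^{-1}$. Then for any integer $j\geq1$,
\[
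\cI(J)\geq\det(CC^*)\det(Q)\Big(e^{-2\sum x_i}-\big(\tfrac43x_1\big)^j\Big).
\]
\end{lemma}

\begin{proof}
The kernel of $J$ is the direct sum of $0\oplus\Ker C$ and of the space of vectors $(u,-C^*(CC^*)^{-1}Gu)$. This decomposition is orthogonal for $\Theta$ and for the Hermitian product. The two forms agree on the first summand. On the second one, they have matrices $Q-T$ and $Q+1$. Moreover $\det(JJ^*)=\det(CC^*)\det(Q+1)$. It follows that
\[
\cI(J)=\det(CC^*)\det(Q)\,\psi,
\]
where $\psi=\prod(1-x_i)$ if at most one $x_i$ exceeds $1$, and $\psi=0$ otherwise.

If $x_1\leq\frac34$, then $\psi\geq e^{-2\sum x_i}$, because $1-x\geq e^{-2x}$ on $[0,\frac34]$. If $x_1>\frac34$, then
\[
\psi\geq\min(0,1-x_1)\geq1-\tfrac43x_1\geq e^{-2\sum x_i}-\big(\tfrac43x_1\big)^j .\qedhere
\]
\end{proof}

Given a non-negative weight $\omega$ with $0<\EE\,\omega<\infty$, write $\tE(\cdot)=\EE(\omega\,\cdot)/\EE\,\omega$. By Jensen's inequality, the expectation of $\omega\big(e^{-2\sum x_i}-(\frac43x_1)^j\big)$ is positive as soon as
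\begin{equation}\label{eq: criterion}
\tE\big(\tfrac43x_1\big)^j<\exp\Big(-2\,\tE\sum x_i\Big).
\end{equation}

\subsection{Differentiation along a curve.}

In this subsection and the next one, the base field is any uncountable algebraically closed field.

\begin{lemma}\label{lemma: diff}
Suppose that $\cM$ is a quotient of a direct sum of copies of the inverses of line bundles $A_1,\dots,A_p$. Let $s\in H^0(\cY,\Lambda)$, and let $\gamma\subset Y_f$ be an irreducible curve. If $s$ has multiplicity at most $\nu$ at some point of $\gamma$, then
\[
\Lambda\cdot\gamma+\nu\max(0,A_1\cdot\gamma,\dots,A_p\cdot\gamma)\geq0 .
\]
Here multiplicities are computed on $\cY$.
\end{lemma}

\begin{proof}
The group $\GG$ acts on $\cY$, and its Lie algebra generates $TP$. The vertical tangent bundle of $\cY\to P$ is the pull-back of $\cM$. Therefore $\Omega_\cY$ is a subbundle of a direct sum of copies of $\OO$ and of the $A_i$.

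Let $\nu_0\leq\nu$ be the smallest multiplicity of $s$ at a point of $\gamma$. The jet of order $\nu_0-1$ of $s$ vanishes at every point of $\gamma$. Its jet of order $\nu_0$ is thus a non-zero section of $S^{\nu_0}\Omega_\cY\otimes\Lambda$ on the reduced curve $\gamma$. This bundle embeds into a direct sum of line bundles $\Lambda+\sum b_iA_i$, with $b_i\geq0$ and $\sum b_i\leq\nu_0$. One of them has a non-zero section on $\gamma$, and so has non-negative degree.
\end{proof}

We shall use the following standard fact to check the hypothesis. Let $U\subset V\otimes\OO$ be a subbundle of rank $r$. The contraction $\bigwedge^{r+1}V^\vee\otimes\det U\to U^\perp$ is surjective. Hence
\begin{equation}\label{eq: perp}
U^\perp\subset V^\vee\otimes\OO\ \text{ is a quotient of a direct sum of copies of }\det U .
\end{equation}

\subsection{Raising the codimension.}

Call a set \emph{countably constructible} if it is a countable union of constructible sets. Its codimension is the least codimension of these sets. As the field is uncountable, a constructible subset of it cannot have smaller codimension. The sets considered below consist of parameters for which $Y_f$ contains an irreducible curve that satisfies a numerical inequality and meets a given closed subset. They are countably constructible, since the Hilbert scheme of $P$ is a countable union of projective schemes.

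Here is the form of the technique of \cite{RY} that we need.

\begin{lemma}\label{lemma: RY}
Let $\rho\colon W'\to W$ be a surjective linear map. Let $\Gamma$ be a connected algebraic group acting linearly on $W'$, such that the subspaces $g\Ker\rho$, for $g\in\Gamma$, span $W'$. Let $\cB\subset W$ and $\cB'\subset W'$ be countably constructible, with $\cB'$ stable under $\Gamma$ and $\rho^{-1}(\cB)\subset\cB'$. If $\codim\cB'\geq j\geq1$, then $\codim\cB\geq j+1$.
\end{lemma}

\begin{proof}
Suppose that $\cB$ contains an irreducible constructible set $Z$ of codimension at most $j$. The irreducible constructible sets $\rho^{-1}(Z)\subset\Gamma\cdot\rho^{-1}(Z)$ lie in $\cB'$. Both therefore have codimension $j$, and they have the same closure $Z'$. This closure is stable under $\Gamma$ and under translation by $\Ker\rho$, hence under translation by every $g\Ker\rho$. Thus $Z'=W'$, which contradicts $j\geq1$.
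\end{proof}

\section{Complete intersections of large codimension.}\label{sect: large}

Fix $d_1,\dots,d_c\geq2$. For any integer $M>c$, we apply Section \ref{sect: tools} with $P=\FF_M$ and $E=\bigoplus_k\cP_{d_k}$. The space $W=W_M$ consists of the tuples of forms of multi-degree $(d_1,\dots,d_c)$ on $\PP^M$, and we denote the universal family by $\cY_M$.

\subsection{Existence of a section.}

\begin{proposition}\label{prop: section 1}
Let $m\geq2$, $c\geq80m$ and $M=m+c$. Then for some $\nu\geq1$,
\[
H^0\big(\cY_M,\nu(\xi-3H)\big)\neq0 .
\]
\end{proposition}

\begin{proof}
\emph{Local description.} Let $\ee_0,\dots,\ee_M$ be the canonical basis. Parametrize a neighbourhood of $o\in\FF_M$ by
\[
x=\ee_0+\tfrac{1}{\sqrt2}u_1\ee_1+u',\qquad \ell=\langle x,\ee_1+v\rangle,
\]
where $u'$ and $v$ lie in $\langle\ee_2,\dots,\ee_M\rangle$. At $o$, the curvature forms of $H$ and $\sigma$ are $\frac12|u_1|^2+|u'|^2$ and $|u'|^2+|v|^2$. The one of $\xi-3H=\sigma-5H$ is thus
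\[
\Theta=|v|^2-\tfrac52|u_1|^2-4|u'|^2 .
\]
The invariant Gaussian measure is obtained by writing $F_k=\sum_\alpha\binom{d_k}{\alpha}^{1/2}a_{k,\alpha}x^\alpha$, with independent standard Gaussian coefficients. Trivialize $\cP_{d_k}$ by
\[
F_k\longmapsto d_k^{-1/2}\big(F_k(x),(\mathrm{d}F_k)_x(\ee_1+v)\big).
\]
The space $\cM_o$ is defined by the vanishing of the coefficients of $x_0^{d_k}$ and $x_0^{d_k-1}x_1$. For $F\in\cM_o$ and $u=(u_1,u')$, one finds
\[
J_F(u,v)=\big(Cu',\ \Delta A_0u+Cv\big),\qquad\Delta=\diag\big(\sqrt{d_k-1}\big)\geq1 .
\]
Here $C$ is the $c\times(M-1)$ matrix of the $a_{k,\alpha}$ attached to the monomials $x_0^{d_k-1}x_i$, $i\geq2$. The $c\times M$ matrix $A_0$ is attached in the same way to the monomials $x_0^{d_k-2}x_1x_i$, $i\geq1$. These two Gaussian matrices are independent.

Restrict to the kernel of the first component of $J_F$. This contributes a factor $\det(CC^*)$ to $\det(J_FJ_F^*)$, and $u$ now lies in $\C\oplus\Ker C$, of dimension $m$. In an orthonormal basis of this space, $A_0$ restricts to a $c\times m$ Gaussian matrix $A$, independent of $C$. Lemma \ref{lemma: linear} applies with $G=\Delta A$ and $T\leq4$. By Proposition \ref{prop: Morse}, it is enough to check \eqref{eq: criterion} for the weight
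\[
\omega=\det(CC^*)^2\det Q,\qquad Q=A^*\Delta(CC^*)^{-1}\Delta A .
\]

\emph{The weighted law.} Write the polar decompositions $A=UR$ and $\Delta A=VS$, so that $S^2=A^*\Delta^2A\geq R^2$. One has
\[
Q=S\Sigma^{-1}S,\qquad\text{where }\Sigma=\big(V^*(CC^*)^{-1}V\big)^{-1}.
\]
Condition on $A$. By unitary invariance of $C$, one can suppose that $V$ is the inclusion of the first $m$ coordinates. Let $K$ be the Gram matrix of the last $c-m$ rows of $C$. The orthogonal complement of these rows has dimension $2m-1$, and $\Sigma$ is the Gram matrix of the projections of the first $m$ rows to this complement. Thus $\Sigma$ has the Wishart law $\cW(m,2m-1)$, it is independent of $K$ and $A$, and $\det(CC^*)=\det K\det\Sigma$. The weight factors as
\[
\omega=(\det K)^2\cdot\det\Sigma\cdot\det(R^2)\cdot\det(U^*\Delta^2U).
\]
Under the weighted law, $\Sigma$ is therefore independent of $A$ and has law $\cW(m,2m)$, while $R^2$ has law $\cW(m,c+1)$.

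\emph{Estimates.} Set $a=c+1-m\geq79m$ and $j=6m$. Since $T\leq4$ and $S^{-2}\leq R^{-2}$, Lemma \ref{lemma: Wishart} gives
\[
\tE\sum x_i\leq4\,\tE\tr(S^{-1}\Sigma S^{-1})\leq 8m\,\tE\tr R^{-2}=\frac{8m^2}{a}\leq\frac{8m}{79}.
\]
The right-hand side of \eqref{eq: criterion} is thus at least $e^{-8j/237}>(0.96)^j$.

On the other hand, $x_1\leq4\|\Sigma\|\,\|R^{-2}\|$, and
\[
\binom{m+j-1}{j}\leq\binom{7m}{m}\leq\Big(\frac{7^7}{6^6}\Big)^m\leq18^m .
\]
By Lemma \ref{lemma: Wishart} and the arithmetic--geometric mean inequality,
\[
\tE\|\Sigma\|^j\leq18^m(5m)^j,\qquad\tE\|R^{-2}\|^j\leq\frac{18^m}{(a-j)^j}\leq\frac{18^m}{(73m)^j}.
\]
Therefore
\[
\tE\big(\tfrac43x_1\big)^j\leq\Big(\frac{16}{3}\cdot\frac{5}{73}\cdot18^{1/3}\Big)^j<(0.96)^j,
\]
and \eqref{eq: criterion} holds.
\end{proof}

\subsection{Ampleness.}

Call an irreducible curve $\gamma\subset\FF_M$ \emph{bad} if $\xi\cdot\gamma<\frac12H\cdot\gamma$. Such a curve satisfies $H\cdot\gamma>0$, since $\xi$ is ample on the fibres of $\FF_M\to\PP^M$. For $x\in\PP^M$, set $W_{M,x}=\{F\in W_M:F(x)=0\}$. Let $\cB_{M,x}\subset W_{M,x}$ be the set of tuples $F$ such that $Y_F$ contains a bad curve meeting the fibre over $x$. By homogeneity, the codimension of $\cB_{M,x}$ does not depend on $x$.

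\begin{proposition}\label{prop: generic 1}
If $m\geq2$, $c\geq80m$ and $M=m+c$, then $\codim\cB_{M,x}\geq1$.
\end{proposition}

\begin{proof}
Let $s$ be a non-zero section of $\nu(\xi-3H)$ on $\cY_M$. The irreducible variety $\cY_M$ surjects onto the variety of pairs $(F,x)$ such that $F(x)=0$. For a general pair, the fibre is a projective space $\PP^{m-1}$, on which $s$ restricts to a non-zero form of degree $\nu$. Hence $s$ has multiplicity at most $\nu$ at \emph{every} point of this fibre.

The fibre of $\cM$ at $(x,\ell)$ is the direct sum of the spaces $(I_x^2+I_\ell)_{d_k}$. So $\cM$ is a quotient of a sum of copies of $U_1^\perp\otimes U_1^\perp$ and $U_2^\perp$. By \eqref{eq: perp}, Lemma \ref{lemma: diff} applies with $A_1=2H$ and $A_2=\sigma$. Suppose that a bad curve $\gamma\subset Y_F$ meets the fibre over $x$. Then $\sigma\cdot\gamma<\frac52H\cdot\gamma$, and the lemma yields
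\[
0\leq(\xi-3H)\cdot\gamma+\tfrac52H\cdot\gamma=\xi\cdot\gamma-\tfrac12H\cdot\gamma<0,
\]
which is absurd.
\end{proof}

\begin{theorem}\label{thm: quadrics}
Let $n\geq1$, $c\geq160n$ and $d_1,\dots,d_c\geq2$. A general complete intersection of multi-degree $(d_1,\dots,d_c)$ in $\PP^{n+c}$ has ample cotangent bundle.
\end{theorem}

\begin{proof}
Set $N=n+c$. For $M>N$, choose a hyperplane $\PP^{M-1}\subset\PP^M$ through $x$, and let $\rho\colon W_{M,x}\to W_{M-1,x}$ be the restriction map. The inclusion $\FF_{M-1}\subset\FF_M$ preserves $\xi$ and $H$, so that $\rho^{-1}(\cB_{M-1,x})\subset\cB_{M,x}$.

The set $\cB_{M,x}$ is stable under the stabilizer $\Gamma\subset\GL_{M+1}$ of $x$, which is connected. The translates of $\Ker\rho$ under $\Gamma$ span $W_{M,x}$, because the ideal of $x$ is generated by linear forms. Thus Lemma \ref{lemma: RY} applies.

By Proposition \ref{prop: generic 1} with $m=2n$, one has $\codim\cB_{N+n,x}\geq1$. After $n$ applications of Lemma \ref{lemma: RY}, the set $\cB_{N,x}$ has codimension at least $n+1$ in $W_{N,x}$, that is, at least $N+1$ in $W_N$. The countably constructible set of pairs $(F,x)$ such that $F\in\cB_{N,x}$ has therefore dimension less than $\dim W_N$, and it does not surject onto $W_N$.

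There is accordingly a tuple $F$ such that $Y_F$ contains no bad curve. This means that $\xi-\frac12H$ is nef on $Y_F$, and Lemma \ref{lemma: open} concludes the proof.
\end{proof}

\begin{remark}
For $n\geq2$, one cannot replace ``general'' by ``smooth'', whatever the codimension. Let $X$ be a smooth intersection of diagonal quadrics. The divisor $X_0=X\cap\{x_0=0\}$ is fixed pointwise by the involution $x_0\mapsto-x_0$. Its conormal bundle $\OO_{X_0}(-1)$ is then a direct summand of $\Omega_{X|X_0}$.
\end{remark}

\section{Complete intersections of arbitrary codimension.}\label{sect: all}

In this section, we fix $c\geq n\geq1$, and we set $N=n+c$ and $a=c-n+1=2c-N+1$. Note that $1\leq a\leq c<N$. We suppose that $d_k\geq10^4N^2/a^2$, and we write
\[
d_k=2\delta_k+e_k,\qquad e_k\in\{1,2\}.
\]
One has
\begin{equation}\label{eq: delta}
\delta:=\min_k\delta_k\geq4800\,N^2/a^2 .
\end{equation}

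\subsection{A model with separated variables.}

For $r\geq 2N+1$, consider
\[
P_r=\PP^N\times\Grass(2,r)\times\Grass(2,r).
\]
Denote its points by $(z,\ell_1,\ell_2)$, the hyperplane class of $\PP^N$ by $h$, and the two Pl\"ucker classes by $\sigma_1$ and $\sigma_2$. Let $W'_r$ be the space of tuples $B=(B_1,\dots,B_c)$, where
\[
B_k(z,y)=\sum_{i=1}^rB_{k,i}(z)\,y_i,\qquad\deg B_{k,i}=\delta_k .
\]
Define
\[
Y'_B=\big\{(z,\ell_1,\ell_2)\in P_r\ :\ B_k(z,\cdot)\text{ vanishes on }\ell_{e_k}\text{ for every }k\big\}.
\]
This is the zero locus of a section of a bundle of rank $2c$. We are in the setting of Section \ref{sect: tools}, with $\GG=\GL_{N+1}\times\GL_r\times\GL_r$, where $B_k$ is acted on by the copy of $\GL_r$ with index $e_k$. The universal family $\cY'_r$ is defined over $\Z$.

\begin{proposition}\label{prop: section 2}
Let $r=3N+1$ and $\Lambda=\sigma_1+\sigma_2-16h$. There is an integer $\nu\geq1$ such that $\nu\Lambda$ has a non-zero section on $\cY'_r$ over any field of characteristic $2$.
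\end{proposition}

\begin{proof}
The group of sections over $\Z$ is the direct sum of the finitely generated free groups $H^0(P_{r,\Z},S^i\cM^\vee\otimes\nu\Lambda)$, for $i\geq0$. If there is a non-zero section over $\C$, one of these groups is not zero. It then contains an element which is not divisible by $2$, and whose reduction modulo $2$ is not zero. It is thus enough to work over $\C$.

\emph{Local description.} Parametrize a neighbourhood of $o\in P_r$ by
\[
z=(1,u),\qquad\ell_e=\langle\ee_1+v_{e,1},\ \ee_2+v_{e,2}\rangle,\qquad v_{e,i}\in\langle\ee_3,\dots,\ee_r\rangle .
\]
At $o$, the curvature of $\Lambda$ is $\Theta=|v|^2-16|u|^2$. Take the $B_{k,i}$ independent, each with the invariant Gaussian law used in Section \ref{sect: large}. The equations are $B_k(z,\ee_i+v_{e_k,i})=0$, for $1\leq k\leq c$ and $i=1,2$. For $B\in\cM_o$, their derivative is
\[
J_B(u,v)=\Delta Au+Cv .
\]
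Here $\Delta$ is diagonal, with each entry $\sqrt{\delta_k}$ repeated twice, and $A$ is a $2c\times N$ Gaussian matrix, given by the linear terms of the $B_{k,1}$ and $B_{k,2}$. The constant terms of the $B_{k,i}$, for $i\geq3$, form a $c\times(r-2)$ Gaussian matrix $C_0$, independent of $A$. Let $C_e$ consist of the rows of $C_0$ such that $e_k=e$. Then $C$ is the direct sum of two copies of $C_1$ and two copies of $C_2$, and in particular $\|C\|\leq\|C_0\|$.

By Proposition \ref{prop: Morse} and Lemma \ref{lemma: linear}, it is enough to check \eqref{eq: criterion} with $T=16$, for the weight
\[
\omega=\det(CC^*)\det Q,\qquad Q=A^*\Delta(CC^*)^{-1}\Delta A .
\]

\emph{The weighted law.} Write $A=UR$, so that
\begin{equation}\label{eq: Q}
Q\geq\delta\,\|C_0\|^{-2}R^2 .
\end{equation}
Complete $U$ into a unitary matrix $(U,U')$, where $U'$ has $a-1$ columns. Jacobi's identity for complementary minors gives
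\[
\omega=\det(R^2)\cdot\det(\Delta^2)\cdot\det\big(U'^*\Delta^{-1}CC^*\Delta^{-1}U'\big).
\]
Under the weighted law, $R^2$ is therefore independent of $(U,C_0)$, and has law $\cW(N,N+a)$.

For fixed $U$, the Cauchy--Binet formula expresses the last factor of $\omega$ as a sum of squared moduli of homogeneous polynomials of degree $a-1$ in the entries of $C_0$. Lemma \ref{lemma: weight} then gives
\[
\tE\|C_0\|^{4N}\leq\binom{3N}{N}(r+a-3)_{2N}\leq\Big(\frac{27}{4}\Big)^N(5N)^{2N}\leq(13N)^{2N}.
\]
By H\"older's inequality, $\tE\|C_0\|^{2i}\leq(13N)^i$ for $1\leq i\leq2N$.

\emph{Estimates.} Take $j=a$, and set $\beta=16\cdot13N/\delta$. By \eqref{eq: delta}, one has $\beta\leq13a^2/(300N)$. Using \eqref{eq: Q} and Lemma \ref{lemma: Wishart}, one finds
\[
\tE\sum x_i\leq\beta\,\tE\tr R^{-2}=\frac{\beta N}{a}\leq\frac{13a}{300}.
\]
The right-hand side of \eqref{eq: criterion} is thus at least $(0.9)^a$. As $a!\geq(a/e)^a$, one also has
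\[
\tE\|R^{-2}\|^a\leq\binom{N+a-1}{a}\frac1{a!}\leq\Big(\frac{2e^2N}{a^2}\Big)^a .
\]
Therefore
\[
\tE\big(\tfrac43x_1\big)^a\leq\Big(\frac43\cdot\frac{13}{300}\cdot2e^2\Big)^a<(0.9)^a,
\]
and \eqref{eq: criterion} holds.
\end{proof}

From now on, $\kk$ is an uncountable algebraically closed field of characteristic $2$.

\begin{proposition}\label{prop: model}
Let $r=2N+1$. There exists $B\in W'_r(\kk)$ such that $\sigma_1+\sigma_2-\frac{16}{5}h$ is nef on $Y'_B$.
\end{proposition}

\begin{proof}
In this proof, an irreducible curve $\gamma\subset P_r$ is \emph{bad} if $(\sigma_1+\sigma_2)\cdot\gamma<\frac{16}{5}h\cdot\gamma$. For any $r$ and any $z\in\PP^N$, let $\cB'_{r,z}\subset W'_r$ be the set of tuples $B$ such that $Y'_B$ contains a bad curve meeting the fibre over $z$. Its codimension does not depend on $z$.

Take first $r=3N+1$, and let $s$ be the section of $\nu\Lambda$ given by Proposition \ref{prop: section 2}. The fibre of $\cY'_r$ over a general pair $(B,z)$ is a product of two Grassmannians of $2$-planes, on which $s$ is not identically zero. Pl\"ucker coordinates have degree at most $2$ on an affine cell. So, on a cell around any point of this fibre, $s$ is a non-zero polynomial of degree at most $4\nu$. Hence $s$ has multiplicity at most $4\nu$ at every point of the fibre.

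The $k$th summand of the fibre of $\cM$ consists of the sums of products $g(z)\lambda(y)$, where either $g$ vanishes at the point of $\PP^N$, or $\lambda\in\ell_{e_k}^\perp$. By \eqref{eq: perp}, Lemma \ref{lemma: diff} applies with the line bundles $h,\sigma_1,\sigma_2$. These are nef, so each has degree at most $\frac{16}5h\cdot\gamma$ on a bad curve $\gamma$. If such a curve in $Y'_B$ met the fibre over $z$, one would have
\[
0\leq\Lambda\cdot\gamma+4\cdot\tfrac{16}{5}\,h\cdot\gamma=(\sigma_1+\sigma_2)\cdot\gamma-\tfrac{16}{5}h\cdot\gamma<0 .
\]
Thus $\codim\cB'_{3N+1,z}\geq1$.

Now let $\rho\colon W'_r\to W'_{r-1}$ be the restriction to $y_r=0$. The inclusion $P_{r-1}\subset P_r$ preserves $h,\sigma_1,\sigma_2$, so that $\rho^{-1}(\cB'_{r-1,z})\subset\cB'_{r,z}$. Let $\Gamma=\GL_r$ act on the variables $y$ in all the $B_k$ at once. It preserves $\cB'_{r,z}$, and the translates of $\Ker\rho$ span $W'_r$. After $N$ applications of Lemma \ref{lemma: RY}, one obtains $\codim\cB'_{2N+1,z}\geq N+1$.

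As $z$ varies in $\PP^N$, these sets do not cover $W'_{2N+1}$. Any $B$ outside their union is suitable.
\end{proof}

\subsection{From the model to complete intersections.}

\begin{theorem}\label{thm: all}
Let $c\geq n\geq1$, $N=n+c$ and $d_1,\dots,d_c\geq10^4N^2/(c-n+1)^2$. A general complete intersection of multi-degree $(d_1,\dots,d_c)$ in $\PP^N$ has ample cotangent bundle.
\end{theorem}

\begin{proof}
Work over $\kk$, with $r=2N+1$, and take $B$ as in Proposition \ref{prop: model}. Let $e\in\{1,2\}$. At a given point of $\FF_N$, the $r$-tuples of forms of degree $e$ which fail to generate $\cP_e$ have codimension $r-1=2N$. Since $\dim\FF_N=2N-1$, one can choose forms $s_{e,1},\dots,s_{e,r}$ of degree $e$ which generate $\cP_e$ everywhere. They define an inclusion of bundles $\cP_e^\vee\subset\OO^r$, hence a morphism $\varphi_e\colon\FF_N\to\Grass(2,r)$. Write $x^{(2)}=(x_0^2,\dots,x_N^2)$, and consider
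\[
\Phi\colon\FF_N\longrightarrow P_r,\qquad(x,\ell)\longmapsto\big(x^{(2)},\varphi_1(x,\ell),\varphi_2(x,\ell)\big).
\]
By \eqref{eq: det}, one has $\Phi^*h=2H$ and $\Phi^*\sigma_e=\xi+2eH$.

Define forms of degree $d_k=2\delta_k+e_k$ by
\[
F_k(x)=\sum_{i=1}^rB_{k,i}\big(x^{(2)}\big)\,s_{e_k,i}(x).
\]
Let $\ell=\langle x,v\rangle$. In characteristic $2$, one has $(x+\tau v)^{(2)}=x^{(2)}+\tau^2v^{(2)}$, whence
\[
F_k(x+\tau v)\equiv\sum_{i=1}^rB_{k,i}\big(x^{(2)}\big)\,s_{e_k,i}(x+\tau v)\pmod{\tau^2}.
\]
The left-hand side vanishes modulo $\tau^2$ exactly when $F_k$ vanishes in $\cP_{d_k}$ at $(x,\ell)$. The right-hand side does so exactly when $B_k(x^{(2)},\cdot)$ vanishes on the plane $\varphi_{e_k}(x,\ell)$. Therefore $\Phi(Y_F)\subset Y'_B$, and the class
\[
\Phi^*\big(\sigma_1+\sigma_2-\tfrac{16}{5}h\big)=2\big(\xi-\tfrac15H\big)
\]
is nef on $Y_F$. Lemma \ref{lemma: open} concludes the proof.
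\end{proof}

\section{Necessary conditions.}\label{sect: necessary}

\subsection{A recurrence for the Segre classes.}

Let $c\geq n\geq2$ and $N=n+c$. Let $X\subset\PP^N$ be a smooth complete intersection of $c$ hypersurfaces of degree $d$. Define integers $s_j$ by
\[
g(u)=\frac{(1+du)^c}{(1+u)^{N+1}}=\sum_{j\geq0}s_ju^j,\qquad s_{-1}=0 .
\]
Since $g(H)=c(TX)^{-1}$, one has $\xi^{n-1+j}\cdot H^{n-j}=s_j\deg X$ on $\PP(TX)$ for $0\leq j\leq n$. If $\Omega_X$ is ample, then $s_0,\dots,s_n$ are therefore positive. The series $g$ satisfies
\[
(1+du)(1+u)g'=\big(cd-N-1-d(n+1)u\big)g,
\]
which translates into
\begin{equation}\label{eq: rec}
(j+1)s_{j+1}+d(n+j)s_{j-1}=\big((c-j)d-N-1-j\big)s_j .
\end{equation}

\subsection{Consequences.}

\begin{proposition}\label{prop: nec 1}
If $\Omega_X$ is ample, then $d(c-n+1)(c-n+2)>(n-1)(2n-1)$. In particular, $d(c-n+1)^2>\frac38n^2$.
\end{proposition}

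\begin{proof}
For $j=n-1$ and $j=n-2$, the relation \eqref{eq: rec} gives respectively
\[
(2n-1)s_{n-2}<(c-n+1)s_{n-1},\qquad(n-1)s_{n-1}<d(c-n+2)s_{n-2}.
\]
Multiplying them gives the first statement. The second one follows from $c-n+2\leq2(c-n+1)$ and $(n-1)(2n-1)\geq\frac34n^2$.
\end{proof}

\begin{proposition}\label{prop: nec 2}
Let $\kappa<8$. For $n$ large enough, no smooth complete intersection of $c\leq\kappa n$ quadrics, of dimension $n$, has ample cotangent bundle.
\end{proposition}

\begin{proof}
Suppose that $\Omega_X$ is ample, so that $c\geq n$ by \cite{Sch}. Set $q_j=s_j/s_{j-1}>0$ for $1\leq j\leq n$. For $d=2$, the relation \eqref{eq: rec} reads
\[
(j+1)q_{j+1}+\frac{2(n+j)}{q_j}=c-n-1-3j .
\]
Fix $\theta$ such that $\max(0,\kappa-4)<\theta<4$, and an integer $b>1+4/(4-\theta)$. For $n$ large and $n-b\leq j\leq n-1$, one obtains
\[
q_{j+1}+\frac4{q_j}\leq\frac{(\kappa-4)n+3b}{n-b}\leq\theta .
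\]
In particular $q_{n-b+1}<4$. Since $4/q_j\geq4-q_j$, one also has $q_{j+1}\leq q_j-(4-\theta)$. It follows that $q_n<4-(b-1)(4-\theta)<0$, a contradiction.
\end{proof}

\appendix

\section{Reminder on Gaussian matrices.}\label{appendix}

Write $(p)_j=p(p+1)\cdots(p+j-1)$. A Gamma variable of parameter $p$ is a sum of $p$ squared moduli of independent standard complex Gaussian variables. Its moment of order $j$ is $(p)_j$, and its moment of order $-j$ is $(p-1-j)!/(p-1)!$ for $j<p$.

We shall use the following inequality, where $\Sigma$ is a positive semi-definite Hermitian matrix of size $q$, and $v$ is uniformly distributed on the unit sphere of $\C^q$:
\begin{equation}\label{eq: sphere}
\|\Sigma\|^j\leq\binom{q+j-1}{j}\int(v^*\Sigma v)^j\,\mathrm{d}v .
\end{equation}
Indeed, if $v_0$ is a unit eigenvector for the largest eigenvalue, then $v^*\Sigma v\geq\|\Sigma\|\,|v_0^*v|^2$, and $\int|v_0^*v|^{2j}\mathrm{d}v=\binom{q+j-1}{j}^{-1}$.

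\subsection{Wishart matrices.}

Let $A$ be a $p\times q$ Gaussian matrix, with $p\geq q$. In its polar decomposition $A=UR$, the isometry $U$ and the positive matrix $R$ are independent. The law of $\Sigma=A^*A=R^2$ is the Wishart law $\cW(q,p)$. Its density is proportional to $(\det\Sigma)^{p-q}e^{-\tr\Sigma}$, see \cite{Goo}. In particular, weighting $\cW(q,p)$ by $\det\Sigma$ gives $\cW(q,p+1)$.

\begin{lemma}\label{lemma: Wishart}
Let $\Sigma$ have law $\cW(q,q+a)$, with $a\geq1$. Then $\EE\,\Sigma=(q+a)\,\mathrm{Id}$ and $\EE\tr\Sigma^{-1}=q/a$. Moreover,
\[
\EE\|\Sigma\|^j\leq\binom{q+j-1}{j}(q+a)_j\qquad\text{for }j\geq1,
\]
\[
\EE\|\Sigma^{-1}\|^j\leq\binom{q+j-1}{j}\frac{(a-j)!}{a!}\qquad\text{for }1\leq j\leq a .
\]
\end{lemma}

\begin{proof}
Write $\Sigma=A^*A$, and let $v$ be a unit vector. Then $v^*\Sigma v=|Av|^2$ is a Gamma variable of parameter $q+a$. The number $(v^*\Sigma^{-1}v)^{-1}$ is the squared distance from $Av$ to $A(v^\perp)$, and so is a Gamma variable of parameter $a+1$. It remains to apply \eqref{eq: sphere} to $\Sigma$ and to $\Sigma^{-1}$.
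\end{proof}

\subsection{Polynomial weights.}

\begin{lemma}\label{lemma: weight}
Let $C$ be a $q\times p$ Gaussian matrix, and let $\phi$ be a holomorphic polynomial of degree at most $b$ in its entries. Then for $j\geq1$,
\[
\EE\big(|\phi|^2\|C\|^{2j}\big)\leq\binom{q+j-1}{j}(p+b)_j\,\EE|\phi|^2 .
\]
\end{lemma}

\begin{proof}
Fix a unit vector $v\in\C^q$. The $p$ entries of $y=v^*C$ are part of a system of independent standard Gaussian coordinates. Write $\phi=\sum_{i\leq b}\phi_i$, where $\phi_i$ is homogeneous of degree $i$ in $y$. The $\phi_i$ are orthogonal for any weight depending only on $|y|$. Polar coordinates in $y$ give
\[
\EE\big(|\phi_i|^2|y|^{2j}\big)=(p+i)_j\,\EE|\phi_i|^2 .
\]
Hence $\EE(|\phi|^2|y|^{2j})\leq(p+b)_j\,\EE|\phi|^2$. One concludes by applying \eqref{eq: sphere} to $CC^*$.
\end{proof}

\begin{thebibliography}{DMR10}

\bibitem[AG24]{AG} M.~Ancona and D.~Gayet, \emph{On the curvatures of random complex submanifolds}, arXiv:2412.02486.

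\bibitem[Bro14]{Bro14} D.~Brotbek, \emph{Hyperbolicity related problems for complete intersection varieties}, Compos. Math. \textbf{150} (2014), 369--395.

\bibitem[Bro16]{Bro16} D.~Brotbek, \emph{Symmetric differential forms on complete intersection varieties and applications}, Math. Ann. \textbf{366} (2016), 417--446.

\bibitem[BD18]{BD} D.~Brotbek and L.~Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. \textbf{212} (2018), 913--940.

\bibitem[CR18]{CR} I.~Coskun and E.~Riedl, \emph{Effective bounds on ampleness of cotangent bundles}, arXiv:1810.07666.

\bibitem[Dar16]{Dar} L.~Darondeau, \emph{Slanted vector fields for jet spaces}, Math. Z. \textbf{282} (2016), 547--575.

\bibitem[Deb05]{Deb} O.~Debarre, \emph{Varieties with ample cotangent bundle}, Compos. Math. \textbf{141} (2005), 1445--1459.

\bibitem[Dem85]{Dem85} J.-P.~Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier \textbf{35} (1985), no.~4, 189--229.

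\bibitem[Dem11]{Dem11} J.-P.~Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7} (2011), 1165--1207.

\bibitem[Den17]{Deng} Y.~Deng, \emph{On the Diverio--Trapani conjecture}, arXiv:1703.07560.

\bibitem[DMR10]{DMR} S.~Diverio, J.~Merker and E.~Rousseau, \emph{Effective algebraic degeneracy}, Invent. Math. \textbf{180} (2010), 161--223.

\bibitem[Ete22]{Ete} A.~Etesse, \emph{Cohomology of twisted symmetric powers of cotangent bundles of smooth complete intersections}, arXiv:2211.08955.

\bibitem[Goo63]{Goo} N.~R.~Goodman, \emph{Statistical analysis based on a certain multivariate complex Gaussian distribution (an introduction)}, Ann. Math. Statist. \textbf{34} (1963), 152--177.

\bibitem[Gro66]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

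\bibitem[RY22]{RY} E.~Riedl and D.~Yang, \emph{Applications of a Grassmannian technique to hyperbolicity, Chow equivalency, and Seshadri constants}, J. Algebraic Geom. \textbf{31} (2022), 1--12.

\bibitem[Sch92]{Sch} M.~Schneider, \emph{Symmetric differential forms as embedding obstructions and vanishing theorems}, J. Algebraic Geom. \textbf{1} (1992), 175--181.

\bibitem[Siu04]{Siu} Y.-T.~Siu, \emph{Hyperbolicity in complex geometry}, in: The legacy of Niels Henrik Abel, Springer, 2004, 543--566.

\bibitem[Xie18]{Xie} S.-Y.~Xie, \emph{On the ampleness of the cotangent bundles of complete intersections}, Invent. Math. \textbf{212} (2018), 941--996.

\end{thebibliography}

\end{document}
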